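\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{R})}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\quad}

\title{Quasi-isometric rigidity of subdirect products of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finitely generated groups that are quasi-isometric to a given finitely presented full subdirect product of closed surface groups, provided that no factor virtually splits off. Up to finite groups they are again such products, and a configuration of real nilpotent Lie groups is a complete invariant. In particular, we find all groups quasi-isometric to the K\"ahler groups of Dimca--Papadima--Suciu. Some of them are not virtually K\"ahler.

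Since subdirect products can be distorted, the proof goes through a quasiflats theorem for polynomially distorted flats in products of hyperbolic planes. The quasi-isometries needed for the classification are built by subdividing the circle.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove the following rigidity and classification theorem.

\begin{thm}\label{main}
Let $G\le \G_1\times\dots\times\G_n$ be a finitely presented full subdirect product of surface groups, and suppose that each $G\cap\G_i$ has infinite index in $\G_i$. A finitely generated group is quasi-isometric to $G$ if and only if it is virtually isomorphic to a finitely presented full subdirect product of $n$ surface groups whose Mal'cev model is isomorphic to that of $G$.
\end{thm}

Here a \emph{surface group} is the fundamental group of a closed orientable surface of genus at least $2$. A subgroup of a product is \emph{subdirect} if it projects onto each factor, and \emph{full} if it meets each factor nontrivially. The Mal'cev model is defined below.

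The algebraic structure of these groups was worked out by Bridson, Howie, Miller and Short \cite{BHMS1,BM,BHMS2}, and they have been prominent in the study of K\"ahler groups since the work of Delzant--Gromov \cite{DG}. Theorem \ref{main} solves for them the two basic problems of Gromov's program \cite{Gr}, quasi-isometric rigidity and quasi-isometric classification. As far as we know, both problems were open even for the kernel of a homomorphism $\G_1\times\G_2\times\G_3\to\Z$.

\head{Bibliographic note}
Quasi-isometries of the ambient product preserve its factors, by Kapovich--Kleiner--Leeb \cite{KKL}; see also \cite{KL,Bo}. This does not apply directly to $G$, which is not cobounded in the product and can be distorted in it. Such subgroups have been told apart by finiteness properties \cite{BHMS1,Ll} and by Dehn functions \cite{LT}. Recently Hagen--Sisto \cite{HS} studied another invariant suited to distorted subgroups, the largest number of bushy trees whose product coarsely embeds. These invariants do not produce quasi-isometries, nor do they identify an unknown group quasi-isometric to $G$.

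\head{The Mal'cev model}
Let $G\le\prod\G_i$ be a finitely generated full subdirect product. The group $L_i=G\cap\G_i$ is normal in $\G_i$, and we write
$$q_i\colon\G_i\to Q_i=\G_i/L_i,\qquad \bar G=G\big/\textstyle\prod L_i\le\prod Q_i.$$
By \cite[Theorem B and Proposition 3.2]{BHMS2}, $G$ is finitely presented if and only if its projection to each $\G_i\times\G_j$ with $i\ne j$ has finite index. In that case each $Q_i$ is virtually nilpotent, and each projection $G\to\G_i$ has finitely generated kernel.

Suppose $G$ is finitely presented. After passing to finite index subgroups of $G$ and of the $\G_i$, each $Q_i$ is torsion-free and nilpotent. It is then a lattice in a simply connected nilpotent Lie group $N_i$, and $\bar G$ is a lattice in a closed connected subgroup
$$H\le N_1\times\dots\times N_n;$$
see \cite[Chapter II]{Ra}. We call this inclusion the \emph{Mal'cev model} of $G$. It does not depend on the finite index subgroups chosen. The group $H$ projects onto each $N_i$, and it inherits two properties from $\bar G$:
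\begin{itemize}
\item[(M1)] $H\cap N_i=1$ for all $i$;
\item[(M2)] $H$ projects onto $N_i\times N_j$ for all $i\neq j$.
\end{itemize}
An \emph{isomorphism of models} consists of a reordering of the factors, followed by Lie group isomorphisms $A_i\colon N_i\to N_i'$ whose product takes $H$ onto $H'$.

The classification comes from a description of the quasi-isometries themselves.

\begin{thm}[Quasi-isometries]\label{qi}
Let $G\le\prod_{i=1}^n\G_i$ and $G'\le\prod_{i=1}^{n'}\G_i'$ be finitely presented full subdirect products of surface groups, with all $Q_i$ and $Q_i'$ torsion-free and nilpotent.
\begin{itemize}
\item[(i)] Let $f\colon G\to G'$ be a quasi-isometry. Then $n=n'$, and after reordering the factors, $f$ is a bounded distance from the restriction of a product of quasi-isometries $f_i\colon\G_i\to\G_i'$. There is an isomorphism of models $(A_i)$ such that each $q_i'f_i$ is a bounded distance from $A_iq_i$.
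\item[(ii)] Every isomorphism of models arises in this way from a quasi-isometry.
\end{itemize}
\end{thm}

For example, fix a surjection $\chi$ from a surface group $\G$ to $\Z$. For an integer $s\ge2$, let $G_s\le\G^4$ be defined by
$$\chi(g_1)=\chi(g_3)+\chi(g_4),\qquad \chi(g_2)=\chi(g_3)+s\chi(g_4).$$
Its model is a plane in $\R^4$, on which the coordinates vanish along four lines of cross-ratio $s$. Hence no two of the groups $G_s$ are quasi-isometric.

\head{Applications to K\"ahler groups}
For $n\ge3$ and $r\ge1$, let $\mathcal K(n,r)$ be the class of kernels of homomorphisms $\G_1\times\dots\times\G_n\to\Z^r$ that are surjective on every factor. The genera are arbitrary. Dimca--Papadima--Suciu \cite{DPS} showed that each class $\mathcal K(n,2)$ contains fundamental groups of smooth projective varieties.

\begin{cor}\label{kernels}
Any two groups in $\mathcal K(n,r)$ are quasi-isometric, and a finitely generated group quasi-isometric to them is virtually isomorphic to one of them. Distinct pairs $(n,r)$ give distinct quasi-isometry classes.
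\end{cor}

\begin{cor}\label{kahler}
Each Dimca--Papadima--Suciu group is quasi-isometric to a subdirect product of surface groups that has no K\"ahler subgroup of finite index.
\end{cor}

\head{Outline}
In Section \ref{flats} we show that a polynomially distorted copy of $\Z^n$ in $(\HH)^n$ lies near finitely many flats. We use the scheme of the quasiflats theorems of Eskin--Farb \cite{EF} and Wortman \cite{Wo}, in which homology produces limit points and polynomial growth bounds their number. Those theorems require linear lower bounds on distances. We replace their homological step by an argument in products of trees, using the extension of geodesics in supports of top-dimensional cycles as in \cite{KL,BKS}.

In Section \ref{split} we deduce that quasi-isometries of subdirect products preserve the factors. An averaging argument then shows that the induced maps of the nilpotent quotients are close to homomorphisms.

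In Section \ref{lift} we go in the other direction, and lift quasi-isometries from the quotients to the surface groups. The construction is in the spirit of those of Whyte \cite{Wh} for trees with a height function and of Behrstock--Neumann \cite{BN} for fattened trees. Here the cyclic order at infinity has to be respected as well.

Section \ref{proofs} contains the proofs of the results stated above.

\head{Conventions}
We say that $\Lambda$ is \emph{virtually isomorphic} to $G'$ if a finite index subgroup of $\Lambda$ maps onto $G'$ with finite kernel. Each surface group acts geometrically on $\HH$, and we identify it with the orbit of a basepoint $o$. Maps defined on a discrete set are extended to its bounded neighborhoods by passing to a nearest point. Products, including $\R^m$, carry the maximum of the metrics on their factors. Nilpotent Lie groups carry left-invariant Riemannian metrics.

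\head{Remarks}
The index hypothesis cannot be dropped from Theorem \ref{main}, since irreducible cocompact lattices in $\PSL^2$ are quasi-isometric to $\G_1\times\G_2$. It is not needed in Theorem \ref{qi}.

\section{Limit points of distorted flats}\label{flats}

Let $X=(\HH)^n$. A \emph{flat} in $X$ is a product of $n$ geodesics, and a \emph{sector} is a product of $n$ geodesic rays issuing from $o$. Throughout this section $m\ge n$, $0<\alpha\le1$, and $\phi=(\phi_1,\dots,\phi_n)\colon\Z^m\to X$ satisfies
\begin{equation}\label{dist}
\kappa^{-1}|x-y|^\alpha-\kappa\le d(\phi(x),\phi(y))\le\kappa|x-y|.
\end{equation}
Named constants and those implied by $O(\cdot)$ depend only on $\kappa$, $\alpha$ and $m$.

\head{Cycles in products of trees}
Let $Y=Y_1\times\dots\times Y_n$, where each $Y_j$ is a metric tree with finitely many edges, some of which may be rays. Let $\psi$ be a proper piecewise linear map to $Y$ from $\R^m$ or from a cube in $\R^m$. Triangulate so that $\psi$ is simplicial, and push forward the mod $2$ fundamental chain. The \emph{support} of $\psi$ is the union of the closed $m$--simplices with nonzero coefficient. It is empty if $m>n$. If $m=n$, a generic point lies in the support exactly when it has an odd number of preimages.

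\begin{lem}\label{support}
Let $B=[-R,R]^m$, and let $\psi\colon B\to Y$ be piecewise linear with all fibers of diameter less than $r$, where $r<R$.
\begin{itemize}
\item[(i)] The support contains a point whose fiber lies in $(-r,r)^m$. In particular, $m=n$.
\item[(ii)] For each $j$ and each vertex $p\in Y_j$, there is a geodesic segment in $\psi(B)$ from $\psi((-r,r)^m)$ to $\psi(\partial B)$ along which the $j$th coordinate moves away from $p$ and the other coordinates are constant.
\end{itemize}
\end{lem}

\begin{proof}
Cover $\psi(B)$ by finitely many nonempty relatively open sets $U$ whose preimages have diameter less than $r$. Choose points $x_U\in\psi^{-1}(U)$ and a subordinate partition of unity $\chi_U$. The map $g=\sum\chi_Ux_U$ satisfies $|g\psi(x)-x|<r$ on $B$. Hence
$$g\psi\colon(B,\partial B)\to(\R^m,\R^m-\{0\})$$
has degree one. It follows that $g(z)=0$ for some $z$ in the support. This proves (i).

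Move $z$ slightly within the support so that none of its coordinates is a vertex. The pushed forward chain is a cycle away from $\psi(\partial B)$. Off that set, then, its coefficient is locally constant in each open $n$--cell of $Y$, and the coefficients around a point of an open $(n-1)$--cell add up to zero.

Now move the $j$th coordinate of $z$ away from $p$. Until we meet $\psi(\partial B)$, we remain in the support along an edge of $Y_j$, and on reaching a vertex we can continue in the support along a different edge. That edge also leads away from $p$. Since the support is compact, we eventually meet $\psi(\partial B)$.
\end{proof}

\head{Moving in one factor}
For $p\in X$, define $u^p\colon\Z^m\to\R^n$ by $u^p_j(x)=d(\phi_j(x),p_j)$. Let $e_1,\dots,e_n$ be the standard basis of $\R^n$. The next lemma says that any one coordinate of $u^p$ can be increased with little effect on the others.

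\begin{lem}\label{step}
We have $m=n$. There are constants $R$ and $\lambda\ge2$ such that for all $x\in\Z^n$, $p\in X$ and $j$, some $y\in\Z^n$ with $|y-x|\le R$ satisfies
$$|u^p(y)-u^p(x)-\lambda e_j|\le\lambda/(8n).$$
\end{lem}

\begin{proof}
Assume $x=0$, let $R$ be a large integer, and let $B=[-R,R]^m$. Any $N$ points of $\HH$ can be mapped to vertices of a finite metric tree so that their mutual distances change by $O(\log N)$; see \cite[Chapter 2]{GH}. Apply this to $\phi_k(B\cap\Z^m)\cup\{p_k\}$ for each $k$. We obtain trees $Y_k$ and a map $\psi\colon B\cap\Z^m\to Y$.

Extend $\psi$ piecewise linearly over $B$, one skeleton at a time, sending each face of a unit cube into the product of the subtrees spanned by the images of its vertices. Unit cubes then have images of diameter $O(\log R)$. By \eqref{dist}, the fibers of $\psi$ have diameter less than $r$, where $r$ is a constant multiple of $(\log R)^{1/\alpha}$. For large $R$, Lemma \ref{support} applies and gives $m=n$.

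Take the segment from Lemma \ref{support}(ii), moving away from the image of $p_j$. It starts within $O(r)$ of $\psi(0)$, so by \eqref{dist} its length is at least $R^\alpha/\kappa-O(r)$. For large $R$ this exceeds $\lambda=R^{\alpha/2}$. Let $y$ be a lattice point nearest to a preimage of the point at distance $\lambda$ along the segment. Then $u^p(y)-u^p(0)=\lambda e_j+O(r)$, and $r/\lambda\to0$ as $R\to\infty$.
\end{proof}

\head{Limit points}
A \emph{limit point} of $\phi$ is a point of $(S^1)^n$ in the closure of $\phi(\Z^n)$ in $(\HH\cup S^1)^n$. Let $\cL$ be the set of limit points, and let $\cL_j\subseteq S^1$ be its $j$th projection.

\begin{lem}\label{shadow}
There is a constant $C$ with the following property. For $x\in\Z^n$ and $p\in X$, let $V(x,p)$ be the set of $w\in(\HH\cup S^1)^n$ such that, for all $j$, the geodesic from $p_j$ to $w_j$ passes within $C$ of $\phi_j(x)$. Then $V(x,p)$ contains a limit point. Moreover, for each integer $t\ge1$, there are at least $(t/6)^n$ points $y\in\Z^n$ with $|y-x|\le Ct$ and $\phi(y)\in V(x,p)$.
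\end{lem}

\begin{proof}
Write $u=u^p$ and fix $v\in[2,3]^n$. We define a sequence starting at $x_0=x$. To pass from $x_t$ to $x_{t+1}$, apply Lemma \ref{step} for each $j$ in turn, four times if $u_j(x_t)\le u_j(x)+t\lambda v_j$ and once otherwise. The total error in each coordinate is at most $\lambda/2$. Thus $u_j$ grows by an amount in $[7\lambda/2,9\lambda/2]$ in the first case, and in $[\lambda/2,3\lambda/2]$ in the second. By induction,
\begin{equation}\label{track}
|u(x_t)-u(x)-t\lambda v|\le3\lambda .
\end{equation}

The points $\phi_j(x_t)$ and $\phi_j(x_{t+1})$ are at most $4nR\kappa$ apart, and both are at distance at least $u_j(x)+t$ from $p_j$. They subtend an angle $O(e^{-u_j(x)-t})$ at $p_j$. Summing over $t$, we see that $\phi(x_t)$ converges to a limit point, and that the sequence and its limit lie in $V(x,p)$ for a suitable $C\ge4nR$.

Now fix $t$ and let $v$ vary. By \eqref{track}, the cubes of side $6\lambda$ centered at the points $u(x_t)$ cover a cube of side $t\lambda$. Hence at least $(t/6)^n$ distinct points $x_t$ occur.
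\end{proof}

\begin{prop}[Distorted flats]\label{quasiflat}
The set $\cL$ is finite. Each point $\phi_j(x)$ is within $C$ of a geodesic with both endpoints in $\cL_j$. The image of $\phi$ is a finite Hausdorff distance from a finite union of sectors.
\end{prop}

\begin{proof}
Given $k$ distinct limit points, choose $x^1,\dots,x^k$ with images so close to them that the sets $V(x^i,o)$ are disjoint. Lemma \ref{shadow} gives
$$k(t/6)^n\le\big(2Ct+2\max_i|x^i|+1\big)^n$$
for all $t$. Thus $k\le(12C)^n$.

By Lemma \ref{shadow} there is a point $\xi\in\cL_j$. Let $p_j$ tend to $\xi$ along the ray from $\phi_j(x)$. For each position of $p_j$, the same lemma gives $\eta\in\cL_j$ such that the ray from $p_j$ to $\eta$ passes within $C$ of $\phi_j(x)$. Eventually $\eta\neq\xi$, and since $\cL_j$ is finite, $\eta$ is constant along a subsequence. The geodesic from $\xi$ to $\eta$ passes within $C$ of $\phi_j(x)$.

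Let $Y_j$ be the union of the rays from $o$ to the points of $\cL_j$. We have shown that the image of $\phi$ lies in a bounded neighborhood of $Y=\prod Y_j$. As in Lemma \ref{step}, $\phi$ is a bounded distance from a proper piecewise linear map $\psi\colon\R^n\to Y$ whose fibers have diameter less than some $r$. The support of $\psi$ is that of a locally finite cycle, so it is a union of $n$--cells of $Y$, which are sectors. It lies in the image of $\psi$. Lemma \ref{support}(i), applied to the cube of radius $3r$ about $x$, shows that the support comes within a bounded distance of every $\psi(x)$.
\end{proof}

\section{Maps of the factors and their quotients}\label{split}

In this section $G$ and $G'$ are as in Theorem \ref{qi}. We regard them as subsets of $X=(\HH)^n$ and $X'=(\HH)^{n'}$. We will use several times that $\bar G$ injects into $\prod_{j\ne i}Q_j$ for each $i$.

\begin{lem}\label{poly}
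The group $G$ is at most polynomially distorted in $\prod\G_i$.
\end{lem}

\begin{proof}
Let $g\in G$ have length $\ell$ in the product. Subgroups of finitely generated nilpotent groups are at most polynomially distorted \cite{Os}. Applying this to $\bar G$, we can write $g=g'l_1\cdots l_n$ with $l_i\in L_i$, where the length of $g'$ in $G$ and the length of $l_i$ in $\G_i$ are bounded by a polynomial in $\ell$.

Choose a finite presentation of $Q_i$ on the generators of $\G_i$. Its relators define finitely many elements of $L_i$. Its Dehn function is polynomially bounded \cite{GHR}, so $l_i$ is a product of polynomially many conjugates of these elements and their inverses, by words of polynomial length. Lifting the generators of $\G_i$ to $G$, we can perform the same conjugations in $G$.
\end{proof}

\head{Flats near a subdirect product}
Let $\partial_i\subseteq S^1$ be the set of endpoints of rays that stay in a bounded neighborhood of $L_i$. It contains the fixed points of the nontrivial elements of $L_i$. It is $\G_i$--invariant because $L_i$ is normal, and so it is infinite.

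Let $\Delta$ be the simplicial join of the discrete sets $\partial_1,\dots,\partial_n$. A simplex of $\Delta$ determines a subset of $X$: take the ray from $o$ to the given vertex in each factor where there is one, and the point $o$ in the others. For a finite subcomplex $\Sigma$, let $|\Sigma|$ be the union of these subsets, with $|\emptyset|=\{o\}$. This set lies in a bounded neighborhood of $\prod L_i\le G$.

Conversely, a sector that lies in a bounded neighborhood of $G$ comes from a simplex of $\Delta$. Indeed, the elements of $G$ whose coordinates other than the $i$th lie in a given bounded set form finitely many cosets of $L_i$.

\begin{prop}[Splitting]\label{product}
Let $f\colon G\to G'$ be a quasi-isometry. Then $n=n'$. After reordering the factors, there are quasi-isometries $f_i\colon\G_i\to\G_i'$ and $\bar f_i\colon Q_i\to Q_i'$ such that $f$ is a bounded distance from $\prod f_i$ on $G$, and $q_i'f_i$ is a bounded distance from $\bar f_iq_i$. All constants depend only on $G$, $G'$ and the quasi-isometry constants of $f$.
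\end{prop}

\begin{proof}
Let $E\cong\R^n$ be a flat in the $\rho$--neighborhood of $G$. By Lemma \ref{poly} for $G'$, the restriction of $f$ to $\Z^n\subseteq E$ satisfies \eqref{dist}, with constants that depend on $E$ only through $\rho$. Lemma \ref{step} rules out $n>n'$. By symmetry, $n=n'$.

We next obtain a map $\Delta\to\Delta'$ from coarse intersections of flats, as in \cite{EF}. Distinct rays from $o$ diverge. Hence $|\Sigma_1|$ lies in a bounded neighborhood of $|\Sigma_2|$ only if $\Sigma_1\subseteq\Sigma_2$, and the intersection of bounded neighborhoods of $|\Sigma_1|$ and $|\Sigma_2|$ is a finite Hausdorff distance from $|\Sigma_1\cap\Sigma_2|$.

Consider the finite subcomplexes $\Sigma$ for which $f(|\Sigma|)$ is a finite Hausdorff distance from $|\Sigma'|$ for some finite $\Sigma'\subseteq\Delta'$. They are closed under finite unions and intersections, since $f$ is a coarse equivalence for the metrics induced from $X$ and $X'$. By Proposition \ref{quasiflat} they include the boundaries of flats, that is, the joins of $n$ pairs of points. Every simplex is the intersection of two such joins, so they include all finite subcomplexes.

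The same holds for a quasi-inverse of $f$. Thus $\Sigma\mapsto\Sigma'$ is an isomorphism between the posets of finite subcomplexes. Vertices are the minimal nonempty subcomplexes, and simplices are the nonempty subcomplexes that are not unions of two smaller ones. So this isomorphism comes from a simplicial isomorphism $f_*\colon\Delta\to\Delta'$. Two distinct vertices are nonadjacent exactly when they lie in the same $\partial_i$. After reordering, then, $f_*(\partial_i)=\partial_i'$.

Fix an ideal triangle $T_i$ with vertices in $\partial_i$. There are $3^n$ flats $E$ that are products of sides of these triangles. For some $\rho$, all of their translates $gE$ with $g\in G$ lie in the $\rho$--neighborhood of $G$ and pass within $\rho$ of $g$. The set $f(gE)$ is a finite Hausdorff distance from the flat determined by $f_*$, so the $i$th coordinates of its limit points are the endpoints of a side of the triangle $f_*(g_iT_i)$. By Proposition \ref{quasiflat}, the $i$th coordinate of $f(g)$ is uniformly close to that side.

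This holds for all three sides. Hence the $i$th coordinate of $f(g)$ is uniformly close to the center of $f_*(g_iT_i)$, which depends only on $g_i$. Let $f_i(g_i)$ be an element of $\G_i'$ nearest to this center. The map $f_i$ is coarsely Lipschitz because the generators of $\G_i$ lift to $G$. A quasi-inverse of $f$ provides a quasi-inverse of $f_i$.

Finally, let $g\in G$ and $l\in L_i$. All coordinates of $f(g)^{-1}f(gl)\in G'$ other than the $i$th are uniformly bounded, so its image in $Q_i'$ lies in a fixed finite set. Thus $q_i'f_i$ has uniformly bounded diameter on the cosets of $L_i$, and it defines a coarsely Lipschitz map $\bar f_i$. Again, a quasi-inverse of $f$ provides a quasi-inverse of $\bar f_i$.
\end{proof}

\head{Averaging}
We need a simple observation. \emph{If $H'$ is a closed connected subgroup of a simply connected nilpotent Lie group $N'$, then any subgroup $M$ contained in a bounded neighborhood of $H'$ is contained in $H'$.} To see this, choose closed subgroups $H'=H_0\lhd H_1\lhd\dots\lhd H_k=N'$ with successive quotients $\R$. If $M\le H_s$ and $s\ge1$, then the image of $M$ in $H_s/H_{s-1}$ is bounded, and so $M\le H_{s-1}$.

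\begin{lem}\label{affine}
Let $H\le\prod_{i=1}^n N_i$ and $H'\le\prod_{i=1}^n N_i'$ be closed connected subdirect subgroups of products of simply connected nilpotent Lie groups. Assume that $H$ satisfies \textup{(M2)} and that $H'$ satisfies \textup{(M1)}. Let $F_i\colon N_i\to N_i'$ be coarsely Lipschitz maps whose product $F$ takes $H$ into a bounded neighborhood of $H'$. Then each $F_i$ is a bounded distance from a homomorphism of abstract groups.
\end{lem}

\begin{proof}
We use induction on the nilpotency class of $\prod N_i'$, starting with the trivial group. Let $Z=\prod Z_i$ be its center, viewed as a vector space.

The subgroup $H'Z/Z$ satisfies (M1). Indeed, if $w\in H'$ has $w_j\in Z_j$ for all $j\ne i$, then $[w,H']\le H'\cap N_i'=1$. As $H'$ projects onto $N_i'$, this gives $w_i\in Z_i$. By induction we may change each $F_i$ by a bounded amount so that it is a homomorphism modulo $Z_i$ and $F_i(1)=1$. The observation above then gives $F(H)\subseteq H'Z$. Put
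$$c_i(x,y)=F_i(xy)^{-1}F_i(x)F_i(y)\in Z_i.$$
For fixed $y$ this is a bounded function of $x$, because $F_i$ is coarsely Lipschitz. We claim that it is bounded in both variables. We prove this for $i=1$.

Bounded subsets of the closed subgroup $H'Z$ lift to bounded subsets of $H'\times Z$. So for $g\in H$, the element $F(g)$ is the product of an element of $H'$ and a uniformly bounded element of $Z$. It follows that for $g,g'\in H$, the vector $(c_i(g_i,g_i'))_i$ is uniformly close to the subspace $H'\cap Z$. By (M1) there is a linear projection $P\colon Z\to Z_1$ that vanishes on this subspace. Therefore
\begin{equation}\label{sum}
c_1(g_1,g_1')+\sum_{j>1}Pc_j(g_j,g_j')
\end{equation}
is bounded on $H\times H$.

Let $K$ be the kernel of $H\to N_1$. It is nilpotent, hence amenable as a discrete group. Fix $g'$, replace $g$ by $gk$ in \eqref{sum}, and average over $k\in K$ with a left-invariant mean. Each term is a bounded function of $k$, so we may average term by term. The first term is unchanged. The others become independent of $g$, because $K$ projects onto each $N_j$ with $j>1$ by (M2). Thus $c_1(g_1,g_1')-c_1(1,g_1')$ is uniformly bounded. Since $c_1(1,\cdot)=0$, the claim follows.

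Let $b(y)$ be the average of $c_i(\cdot,y)$ for a right-invariant mean on $N_i$. The function $b$ is bounded. Averaging the identity
$$c_i(x,y)+c_i(xy,z)=c_i(y,z)+c_i(x,yz)$$
over $x$ gives $c_i(y,z)=b(y)+b(z)-b(yz)$. Hence $y\mapsto F_i(y)b(y)^{-1}$ is a homomorphism.
\end{proof}

\section{Lifting quasi-isometries to the hyperbolic plane}\label{lift}

This section is independent of the previous two. Its goal is the following.

\begin{prop}[Lifting]\label{lifting}
Let $q\colon\G\to Q$ and $q'\colon\G'\to Q'$ be surjections from surface groups, both with nontrivial kernel. For every quasi-isometry $\beta\colon Q\to Q'$ there is a quasi-isometry $f\colon\G\to\G'$ such that $q'f$ is a bounded distance from $\beta q$.
\end{prop}

\head{Heights of arcs}
We use the disc model centered at $o$, and normalize arc length so that $|S^1|=1$. Arcs are closed, proper and nondegenerate. For an arc $J$, let $z_J$ be the point at Euclidean distance $|J|$ from $S^1$ on the radius through the midpoint of $J$. Every point other than $o$ has this form. The distance between $z_{J}$ and $z_{J'}$ is bounded exactly when $J$ and $J'$ have comparable lengths and their distance is at most comparable to these lengths.

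A homeomorphism $\Phi$ of $S^1$ is \emph{quasisymmetric} if it takes adjacent arcs of equal length to arcs of uniformly comparable length. It then extends to a quasi-isometry $f$ of $\HH$ for which $d(f(z_J),z_{\Phi J})$ is bounded \cite{BA}. Define \emph{heights} in $Q'$ by
$$h(J)=\beta q(z_J),\qquad h'(J)=q'(z_J).$$
It suffices to find a quasisymmetric $\Phi$ for which $d(h(J),h'(\Phi J))$ is bounded.

\begin{lem}\label{heights}
There are an integer $D$ and a number $c\in(0,1/3]$ such that the following statements hold for $h$, and also for $h'$.
\begin{itemize}
\item[(i)] If two arcs meet and their lengths differ by a factor of at most $3^s$, with $s\ge1$ an integer, then their heights are at most $sD$ apart.
\item[(ii)] Every arc $J$ contains a point $v$ such that $d(h(J_1),h(J))\le D$ for all arcs $J_1\ni v$ with $|J_1|\le|J|$.
\item[(iii)] If $y\in Q'$ and $d(y,h(J))\le D+1$, then the middle third of $J$ contains an arc $J_1$ with $|J_1|\ge c|J|$ and $d(y,h(J_1))\le D$.
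\end{itemize}
\end{lem}

\begin{proof}
We treat $h$, since $h'$ is a function of the same form. Part (i) holds because $\beta q$ is coarsely Lipschitz.

For (ii), let $g\in\G$ be nearest to $z_J$. The length of $g^{-1}J$ has a uniform positive lower bound. The attracting fixed points of elements of $\ker q$ form a nonempty $\G$--invariant subset of $S^1$, so they are dense. Hence $g^{-1}J$ contains the attracting point $\gamma^+$ of one of finitely many fixed elements $\gamma\in\ker q$. Let $v=g\gamma^+$. The points $z_{J_1}$ in question are uniformly close to the ray from $z_J$ to $v$, and hence to the coset $g\langle\gamma\rangle$. The map $q$ is constant on this coset.

Choose $D$ so that (i) and (ii) hold and $\beta(Q)$ is $D$--dense. For (iii), apply (ii) to the middle ninth of $J$, and let $J_0$ be the arc of length $\varepsilon|J|$ centered at the resulting point. Then $d(y,h(J_0))\le4D+1$ for all $\varepsilon\le1/9$. Paths in $Q$ lift to $\G$, so there is a $g\in\G$ with $d(y,\beta q(g))\le D$ whose distance from $z_{J_0}$ is bounded independently of $\varepsilon$, $J$ and $y$. For a small fixed $\varepsilon$, this point is $z_{J_1}$ for an arc $J_1$ in the middle third of $J$ whose length is comparable to $\varepsilon|J|$.
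\end{proof}

\head{Subdividing matched arcs}
Let $a$ and $b$ be positive integers. An arc $I$ is \emph{tame} for $h$ if $d(h(J),h(I))\le a$ whenever $J$ contains an endpoint of $I$ and $|J|\le|I|$. A pair of arcs $(I,I')$ is \emph{matched} if $I$ is tame for $h$, $I'$ is tame for $h'$, and $d(h(I),h'(I'))\le b$.

We want to subdivide a matched pair into matched pairs without increasing $b$. To do so, we make the heights in each arc travel back and forth between $h(I)$ and $h'(I')$, and we pair the two subdivisions after a shift by half a period.

\begin{lem}\label{subdivide}
Suppose that $a\ge(s+1)D$, where $s$ is an integer with $3^s\ge6/c$, and that $b\ge2a+8D$. There are constants $0<\nu<1$ and $K$ with the following property. If $(I,I')$ is matched, then the interiors of $I$ and $I'$ can be subdivided into arcs $I_t$ and $I_t'$, indexed counterclockwise by $t\in\Z$, such that each pair $(I_t,I_t')$ is matched and
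\begin{equation}\label{lengths}
K^{-1}\nu^{|t|}\le\frac{|I_t|}{|I|},\ \frac{|I_t'|}{|I'|}\le\min\{K\nu^{|t|},1/4\}.
\end{equation}
\end{lem}

\begin{proof}
Let $k=b+2(a+D)$. Choose a path $h(I)=y_0,y_1,\dots,y_k=h'(I')$ in $Q'$, with steps of length at most $1$, that is stationary during its first $a+D$ steps and its last $a+D$ steps.

Cut $I$ at the points at distance $2^{-j}|I|$ from either endpoint, for all $j\ge1$. This gives a bi-infinite sequence of \emph{blocks}. Each block $W$ is half of a subarc of $I$ containing an endpoint of $I$, so $d(h(W),h(I))\le a+D$. Change the first $a+D$ steps of the path so that it starts at $h(W)$. This moves each $y_i$ by at most $a+D$.

Following the modified path with Lemma \ref{heights}(iii), we find arcs
$$W=J_0\supset J_1\supset\dots\supset J_k$$
such that $J_{i+1}$ lies in the middle third of $J_i$, $|J_{i+1}|\ge c|J_i|$, and $d(h(J_i),y_i)\le a+2D$. For $i<k$, give the label $i$ to the closures of the two components of $J_i-J_{i+1}$. Give the label $k$ to the two halves of $J_k$. A piece with label $i$ has length between $|J_i|/3$ and $2|J_i|/3$, so its height is within $a+3D$ of $y_i$.

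Doing this in every block subdivides the interior of $I$ into pieces whose labels repeat the pattern
$$0,1,\dots,k,k,\dots,1,0.$$
The lengths of adjacent pieces differ by a factor of at most $2/c$.

We now make the pieces tame. At the common endpoint of two adjacent pieces, center an arc $U$ of half the length of the shorter piece. Move this endpoint to a point $v\in U$ given by Lemma \ref{heights}(ii). When all endpoints have been moved, the length of each piece has changed by a factor between $1/2$ and $3/2$. A piece with label $i$ now has height within $a+4D$ of $y_i$.

Let $P$ be a new piece with endpoint $v\in U$. Then $c|P|/6\le|U|\le|P|$. Let $J\ni v$ be an arc with $|J|\le|P|$. If $|J|\ge|U|$, then $d(h(J),h(P))\le sD$ by Lemma \ref{heights}(i). Otherwise $d(h(J),h(U))\le D$, and so $d(h(J),h(P))\le(s+1)D$. Hence $P$ is tame.

Perform the same construction in $I'$ with the reversed path, again using the label $i$ for the pieces that correspond to $y_i$. The labels now repeat the pattern
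$$k,\dots,1,0,0,1,\dots,k.$$
The two bi-infinite sequences of labels differ by a shift of $k+1$ places. We can therefore number the pieces so that $I_t$ and $I_t'$ have the same label for all $t$, with $I_0$ and $I_0'$ coming from central blocks. Then $d(h(I_t),h'(I_t'))\le2a+8D\le b$.

Each block contributes $2k+2$ pieces, whose lengths are comparable to its own and do not exceed it. This gives \eqref{lengths} with $\nu=2^{-1/(2k+2)}$.
\end{proof}

\head{The boundary homeomorphism}
Cut $S^1$ at two distinct points obtained from Lemma \ref{heights}(ii) for $h$. Cut a second copy of $S^1$ at two such points for $h'$. For large enough $a$ and $b$, satisfying the hypotheses of Lemma \ref{subdivide}, this gives two matched pairs. Apply the lemma repeatedly.

We call the arcs obtained in the first circle \emph{cells}, and we call the $I_t$ the \emph{children} of $I$. We also count $S^1$ as a cell with two children. The \emph{nodes} of a cell are its endpoints and those of its children. By \eqref{lengths}, the endpoints of the arcs we have constructed are dense in both circles. Their correspondence preserves cyclic order, so it extends to a homeomorphism $\Phi$ that takes each cell to the arc matched with it.

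Let $\sigma(J)=|\Phi J|/|J|$. We write $\asymp$ for equality up to a uniformly bounded factor. By \eqref{lengths}, $\sigma(I_t)\asymp\sigma(I)$.

\begin{lem}\label{slope}
Let $J$ be an arc that lies in a cell $I$ and contains a node of $I$. Then $\sigma(J)\asymp\sigma(I)$, and $d(h(J),h'(\Phi J))$ is uniformly bounded.
\end{lem}

\begin{proof}
Suppose first that $I\ne S^1$ and that $J$ contains a child of $I$. The latter is automatic if $J$ contains an endpoint of $I$. Choose $I_t\subseteq J$ with $|t|$ minimal. Every child that meets $J$ has an index of absolute value at least $|t|-1$. By \eqref{lengths}, $|J|\asymp|I_t|$ and $|\Phi J|\asymp|\Phi I_t|$. Both statements follow, the second by Lemma \ref{heights}(i).

If $I\ne S^1$ and $J$ contains no child, then $J$ lies in some $I_t\cup I_{t+1}$ and contains the common endpoint. The previous case, applied within $I_t$ and $I_{t+1}$ to the nondegenerate parts of $J$, gives $\sigma(J)\asymp\sigma(I)$. Tameness and Lemma \ref{heights}(i) show that $h(J)$ and $h'(\Phi J)$ are uniformly close to $h(I_t)$ and $h'(\Phi I_t)$ respectively.

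If $I=S^1$, the same argument applies after cutting $J$ at the nodes into at most three arcs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lifting}]
Every arc contains a node of the smallest cell in which it lies. By Lemma \ref{slope}, then, $d(h(J),h'(\Phi J))$ is bounded over all arcs. It remains to show that $\Phi$ is quasisymmetric.

Let $J_1$ and $J_2$ be adjacent arcs of equal length, and let $I$ be the smallest cell containing their union. By symmetry it suffices to show that $\sigma(J_1)\asymp\sigma(I)$. By Lemma \ref{slope}, this will follow if the smallest cell containing $J_1$ is a bounded number of generations below $I$.

We may assume that $J_1\subseteq I^2\subseteq I^1$, where $I^1$ is a child of $I$ and $I^2$ is a child of $I^1$. Since $J_2\not\subseteq I^1$, the arc $J_2$ contains a child of $I^1$ adjacent to $I^2$. Adjacent children have comparable lengths, so $|I^2|\asymp|J_2|=|J_1|$. Lengths shrink by a factor of at least $4$ in each further generation, which gives the required bound.
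\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{qi}]
For (i), take $f_i$ and $\bar f_i$ from Proposition \ref{product}. The $\bar f_i$ extend to quasi-isometries $F_i\colon N_i\to N_i'$ whose product takes $H$ to within a finite Hausdorff distance of $H'$. By Lemma \ref{affine}, $F_i$ is a bounded distance from a homomorphism. Restrict this homomorphism to $Q_i$, and extend it to a Lie group homomorphism $A_i\colon N_i\to N_i'$ by Mal'cev's theorem \cite[Chapter II]{Ra}.

The map $A_i$ is still a bounded distance from $F_i$. Its kernel is therefore compact and its image cocompact, so it is an isomorphism. The subgroups $(\prod A_i)(H)$ and $H'$ are a finite Hausdorff distance apart. They are equal by the observation before Lemma \ref{affine}.

For (ii), each $A_i$ is a bounded distance from a quasi-isometry $Q_i\to Q_i'$. Lift it to $f_i\colon\G_i\to\G_i'$ using Proposition \ref{lifting}. The group $G$ is the full preimage of $\bar G$, so the word distance from a point of $\prod\G_i$ to $G$ equals the distance from its image to $\bar G$. The same is true for $G'$. Hence $\prod f_i$ takes $G$ to within a finite Hausdorff distance of $G'$.

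This gives a coarse equivalence $G\to G'$ for the metrics induced from the products. Those metrics are proper and left-invariant, so they are coarsely equivalent to word metrics on $G$ and $G'$. A coarse equivalence between word metrics is a quasi-isometry.
\end{proof}

For rigidity we use the theorem, completed by Markovic \cite{Ma}, that a group of uniformly quasisymmetric orientation preserving homeomorphisms of $S^1$ is conjugate into $\PSL$ by a quasisymmetric homeomorphism.

\begin{proof}[Proof of Theorem \ref{main}]
Passing to finite index subgroups, we may assume that the $Q_i$ are torsion-free and nilpotent. They are infinite by hypothesis. The ``if'' statement follows from Theorem \ref{qi}(ii).

Let $\Lambda$ be quasi-isometric to $G$. Left translation on $\Lambda$ gives a proper cobounded quasi-action on $G$ by uniform quasi-isometries. By Proposition \ref{product}, $\Lambda$ permutes the factors. After passing to a finite index subgroup, we obtain a cobounded quasi-action on each factor $\HH$ that preserves the orientation of $S^1$.

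Quasi-isometries of $\HH$ with uniform constants and equal boundary values are uniformly close. Markovic's theorem therefore gives quasi-isometries $\theta_i$ of $\HH$ that conjugate these quasi-actions, up to a uniformly bounded error, to actions $\rho_i\colon\Lambda\to\PSL$. The product action $\rho$ on $X$ is proper, so it has finite kernel. Its orbits are a finite Hausdorff distance from $\theta(G)$, where $\theta=\prod\theta_i$.

We claim that each $\rho_i(\Lambda)$ is discrete. Let $T$ be its closure, and let $h\colon\HH\to Q_i$ be the composition of a quasi-inverse of $\theta_i$ with $q_i$. This map is coarsely Lipschitz and unbounded. The maps of $Q_i$ given by Proposition \ref{product} have uniform constants, so for some $C$,
\begin{equation}\label{uniform}
d(h(\tau x),h(\tau y))\le C\,d(h(x),h(y))+C
\end{equation}
for all $\tau\in\rho_i(\Lambda)$ and $x,y\in\HH$. After increasing $C$, this holds for all $\tau\in T$.

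Suppose that $T$ is not discrete. Its identity component is not an elliptic or hyperbolic one-parameter group, since the normalizers of those groups do not act coboundedly. So in a suitable upper half-plane model, $T$ contains all horizontal translations, and $T$ either equals $\PSL$ or fixes $\infty$. Being cobounded, $T$ also contains a nontrivial dilation.

The map $q_i$ is bounded along the axis of a nontrivial element of $L_i$. Hence $h$ is bounded along some geodesic, and therefore along some vertical ray descending to the real axis. Translating and dilating this ray, and using \eqref{uniform}, we see that $h$ has uniformly bounded diameter on all descending vertical rays. Any two points lie on descending rays whose initial points are at distance at most $1$. Thus $h$ is bounded. This contradiction proves the claim.

Each $\rho_i(\Lambda)$ is now a cocompact Fuchsian group. Passing to a finite index subgroup once more, we may assume that each $\G_i'=\rho_i(\Lambda)$ is a surface group. Then $G'=\rho(\Lambda)$ is a subdirect product of the $\G_i'$. It is quasi-isometric to $G$, and so it is finitely presented.

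The unbounded set $\theta(L_i)$ lies in a bounded neighborhood of $G'$. Hence infinitely many elements of $G'$ have all coordinates but the $i$th in a fixed finite set. The quotient of two of them is a nontrivial element of $G'\cap\G_i'$, so $G'$ is full. Its Mal'cev model is isomorphic to that of $G$ by Theorem \ref{qi}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{kernels}]
A group in $\mathcal K(n,r)$ is full and projects onto each pair of factors, so it is finitely presented \cite{BHMS2}. Its model is
$$\{x_1+\dots+x_n=0\}\le(\R^r)^n.$$
The first and last assertions follow from Theorem \ref{qi}.

Let $G'$ have this model, with each $Q_i'$ torsion-free and nilpotent. Then $G'$ is normal in $\prod\G_i'$, the quotient is abelian of rank $r$, and the image of each $\G_i'$ has finite index in it. Choose a torsion-free finite index subgroup of the quotient that lies in all of these images, and let $\G_i''\le\G_i'$ be its preimage. Then $G'\cap\prod\G_i''$ belongs to $\mathcal K(n,r)$. The remaining assertion follows from Theorem \ref{main}.
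\end{proof}

\begin{proof}[Proof of Corollary \ref{kahler}]
Let $\G$ be a surface group, and let $\chi\colon\G\to\Z^2$ be a surjection that factors through a free group. Let $G\in\mathcal K(n,2)$ be the kernel of the sum map $\G^n\to\Z^2$. By Corollary \ref{kernels}, it suffices to show that no finite index subgroup $G_0\le G$ is the fundamental group of a compact K\"ahler manifold $M$.

Suppose otherwise, and let $\G_i^0$ be the projections of $G_0$. The surjections $G_0\to\G_i^0$ have finitely generated kernels, so they are induced by holomorphic maps from $M$ to compact Riemann surfaces \cite{Ca}. The kernel of
$$\textstyle\bigoplus_i H^1(\G_i^0;\R)\to H^1(M;\R)$$
is thus a Hodge substructure, and so is its projection $U\subseteq H^1(\G_1^0;\R)$.

The space $U$ is nonzero, since it contains the classes pulled back by $\chi$. So it contains the real and imaginary parts of a nonzero holomorphic $1$--form, and their cup product is nonzero. On the other hand, every class in $U$ vanishes on $G_0\cap\G_1^0$, which has finite index in $\ker\chi$. All classes in $U$ therefore factor through $\chi$, and hence through one free group. Their cup products vanish, which is a contradiction.
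\end{proof}

\end{document}
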